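\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\title{Newton polygons of general Galois covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group of order prime to $p$. For a $G$-cover of curves $X\to Y$ in characteristic $p$, the representation of $G$ on $H^1(X,\cO_X)$ bounds the Newton polygon of $X$ from below and its $p$-rank from above. We prove that for abelian $G$ the general member of every family of $G$-covers attains both bounds, that is, it is $\mu$-ordinary. There is no further condition on $p$, on the genus of $Y$ or on the ramification. This removes the restrictions in theorems of Bouw and of Lin, Mantovan and Singal. For arbitrary $G$ we determine the Newton polygon of the general member when the genus of $Y$ exceeds an explicit bound; the only new obstruction is a parity attached to each symplectic representation of $G$. In particular, for fixed $G$, every \'etale $G$-cover of a general curve of large genus is ordinary.
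\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be the algebraic closure of $\mathbb{F}_p$. A cyclic cover of the projective line over $\K$, of degree $m$ prime to $p$, has an affine equation
\begin{equation}\label{cyclic}
y^m=(x-t_1)^{a_1}\cdots(x-t_r)^{a_r},
\end{equation}
where $0<a_i<m$, $\gcd(m,a_1,\dots,a_r)=1$, and $m$ divides $a_1+\dots+a_r$. For many choices of the exponents no curve \eqref{cyclic} is ordinary. The reason is that Frobenius permutes the eigenspaces of the Galois group on $H^1(X,\cO_X)$, and these may have different dimensions. The same happens for any Galois cover of degree prime to $p$, and one may ask whether anything else constrains the Newton polygon of a general cover.

For \'etale abelian covers of the generic curve nothing does: they are ordinary, by work of Nakajima \cite{Na} and Zhang \cite{Zh}. For ramified abelian covers, Bouw \cite{Bo} proved that the resulting upper bound for the $p$-rank is attained if $p$ is large with respect to the degree and the number of branch points. She also proved this for the curves \eqref{cyclic} with $r\le4$ or $p\equiv\pm1\pmod m$. The corresponding bound for the Newton polygon is the $\mu$-ordinary polygon of a Shimura variety; see \cite{Mo}. Li, Mantovan, Pries and Tang \cite{LMPT} constructed infinite sequences of families \eqref{cyclic} which attain it. Lin, Mantovan and Singal \cite{LMS} showed that it is attained by abelian covers of the line with at most five branch points, provided that $p$ is large. For non-abelian groups there are further obstructions, since Raynaud \cite{R2} proved that every curve of genus at least two has a non-ordinary \'etale Galois cover of degree prime to $p$.

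We answer the question for all abelian covers, and for arbitrary groups when the base curve has large genus. The following notation is used in the whole paper.

Let $G$ be a finite group of order prime to $p$. A $G$-cover $X\to Y=X/G$ of smooth connected projective curves has \emph{type} $(h,r)$ if $Y$ has genus $h$ and there are $r$ branch points. We assume that $X$ has genus at least two. A \emph{family} $\cH$ is an irreducible component of the moduli stack over $\K$ of $G$-covers of type $(h,r)$ with ordered branch points. A property holds for the \emph{general member} of $\cH$ if it holds on a dense open subset.

For an irreducible representation $\rho$ of $G$ over $\K$, with dual $\rho^\vee$, put
$$c(\rho)=\dim\Hom_G(\rho,H^1(X,\cO_X)),\qquad n(\rho)=c(\rho)+c(\rho^\vee).$$
These numbers are constant on $\cH$ and are given by the Chevalley--Weil formula. Raising matrix entries to the $p$-th power gives a permutation $\rho\mapsto\rho^{(p)}$ of the irreducible representations. Let $\oo=\{\rho_i\mid i\in\mathbb{Z}/\ell\}$ be an orbit, of length $\ell$, with $\rho_{i+1}=\rho_i^{(p)}$. Then $d=\dim\rho_i$ and $n=n(\rho_i)$ do not depend on $i$. Let $\mu(\oo)$ be the list of slopes
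\begin{equation}\label{mu}
\frac{\#\{i\in\mathbb{Z}/\ell\mid c(\rho_i)<j\}}{\ell},\qquad j=1,\dots,n,
\end{equation}
each taken $\ell d$ times. The union of the lists $\mu(\oo)$ defines a polygon $\mu(\cH)$, and the Newton polygon of every member of $\cH$ lies on or above it. For abelian $G$ it is the $\mu$-ordinary polygon.

\begin{theorem}\label{th1}
Let $G$ be abelian of order prime to $p$, and let $\cH$ be any family of $G$-covers. Then the general member of $\cH$ has Newton polygon $\mu(\cH)$. In particular its $p$-rank equals Bouw's bound
$$\sum_{\oo}\#\oo\cdot\min_{\rho\in\oo}c(\rho).$$
\end{theorem}

For cyclic covers of the line this reads as follows, where $\{\cdot\}$ is the fractional part.

\begin{corollary}\label{cor}
For $0\ne b\in\mathbb{Z}/m$, let $c(b)=-1+\sum_i\{ba_i/m\}$. Let $p$ be any prime not dividing $m$, and let $t_1,\dots,t_r$ be general. Then the slopes of the curve \eqref{cyclic} are the numbers
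$$\frac{\#\{b'\in\oo(b)\mid c(b')<j\}}{\#\oo(b)},\qquad 0\neq b\in\mathbb{Z}/m,\quad 1\le j\le c(b)+c(-b),$$
where $\oo(b)$ is the orbit of $b$ under multiplication by $p$.
\end{corollary}

For non-abelian groups one more invariant is needed. Call $\rho$ \emph{symplectic} if it has a non-degenerate $G$-invariant alternating form. This forces $|G|$ to be even and $p$ to be odd, and it depends only on the orbit of $\rho$. For such $\rho$, let $a(\rho)$ be the multiplicity of $\rho$ in the space of exact regular differentials of $X$. Its parity is constant on $\cH$; see Lemma \ref{parity}. For a symplectic orbit $\oo$ we have $n=2c$ with $c=c(\rho_i)$. Put
$$\lambda=\frac{\#\{1\le j\le 2\ell\mid a(\rho_1)+\dots+a(\rho_j)\text{ is odd}\}}{2\ell}.$$
If $c\ge1$, let $\nu(\oo)$ be the list consisting of $c-1$ slopes $0$, $c-1$ slopes $1$, and the two slopes $\lambda$ and $1-\lambda$, each taken $\ell d$ times. When all the $a(\rho_i)$ are even, $\nu(\oo)=\mu(\oo)$.

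\begin{theorem}\label{th2}
Let $G$ be any group of order prime to $p$, and let $\delta$ be the largest dimension of its irreducible representations. Let $\cH$ be a family of $G$-covers of type $(h,r)$ with
\begin{equation}\label{large}
h\ge 2|G|+\delta\,(4|G|+r).
\end{equation}
Then the slopes of the general member of $\cH$ are given by
\begin{itemize}
\item the lists $\mu(\oo)$, for the orbits $\oo$ which are not symplectic;
\item the lists $\nu(\oo)$, for the symplectic orbits $\oo$.
\end{itemize}
\end{theorem}

Odd parities occur for every $h$; see Remark \ref{quaternion}. They do not occur for \'etale covers. Hence Raynaud's phenomenon disappears when the group is fixed and the genus grows.

\begin{theorem}\label{th3}
Let $G$ and $\delta$ be as in Theorem \ref{th2}, and let $Y$ be a general curve of genus $h\ge(4\delta+2)|G|$. Let $Z\to Y$ be a connected \'etale Galois cover whose group has a normal $p$-subgroup with quotient $G$. Then $Z$ is ordinary.
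\end{theorem}

Section \ref{sec2} collects the facts on Hurwitz stacks and de Rham cohomology that we use. Section \ref{sec3} reduces the computation of the Newton polygon to a transversality statement, and proves Theorem \ref{th1} and Corollary \ref{cor}. Theorems \ref{th2} and \ref{th3} are proved in Section \ref{sec4}. Apart from the dihedral case in Remark \ref{dihedral}, we do not treat non-abelian covers of curves of small genus.

The subspaces of de Rham cohomology built from Frobenius and Verschiebung are horizontal for the Gauss--Manin connection. If one of them is not transversal to the Hodge filtration, then a certain sum of products of differentials vanishes. For abelian $G$ the sum has a single term, so this is impossible. For other groups we examine the sum at the nodes of a degenerate cover. Infinitesimal arguments of this kind have been used to study non-ordinary loci by Koblitz \cite{Ko} and Ogus \cite{Og}, and the same product of differentials is used in characteristic zero by Landesman and Litt \cite{LL}. The degeneration comes from a pigeonhole argument of Dunfield and Thurston \cite{DT}.

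\section{Background and Preliminary Results}\label{sec2}

We use the following result of Abramovich, Corti and Vistoli \cite[Sections 3 and 4]{ACV}.

\begin{theorem}\label{acv}
For $2h-2+r>0$, the admissible $G$-covers of stable $r$-pointed curves of genus $h$ form a Deligne--Mumford stack $\overline{\mathcal{A}}_{h,r}$ which is smooth and proper of relative dimension $3h-3+r$ over $\mathbb{Z}[1/|G|]$. The covers of smooth curves are dense in every fibre.
\end{theorem}

The Witt ring $W(\K)$ is strictly henselian. By Stein factorization, every connected component of $\overline{\mathcal{A}}_{h,r}\otimes W(\K)$ therefore has geometrically irreducible fibres.

Let $\overline{\cH}$ be the closure of a family $\cH$ in $\overline{\mathcal{A}}_{h,r}\otimes\K$. Choose an irreducible variety $S$ which is \'etale over $\overline{\cH}$, and let $L=\K(S)$. Unless stated otherwise, $X$ denotes from now on the corresponding smooth curve over $L$. By Grothendieck's specialization theorem \cite[Theorem 2.3.1]{K2}, $X$ has the same Newton polygon as the general member of $\cH$.

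Let $H=H^1_{\rm dR}(X/L)$ and $\Omega=H^0(X,\Omega^1_{X/L})$. The subspace $\Omega$ is maximal isotropic for the cup product $\langle\ ,\ \rangle$, and $H/\Omega=H^1(X,\cO_X)$. For an $L$-vector space $M$, write $M^{(p)}$ for its base change by the Frobenius of $L$. The Frobenius and Verschiebung isogenies of the Jacobian induce linear maps
$$F\colon H^{(p)}\to H,\qquad V\colon H\to H^{(p)}.$$
Let $\nabla$ be the Gauss--Manin connection, and let $\kappa\colon\mathrm{Der}(L/\K)\to H^1(X,T_X)$ be the Kodaira--Spencer map. All these structures are compatible with the action of $G$. In the next lemma, (i) and (ii) are due to Oda \cite{Od}, (iii) is the functoriality of $\nabla$, and (iv) is in \cite[Section 1.4]{K1}.

\begin{lemma}\label{facts}
The following hold.
\begin{itemize}
\item[(i)] $\ker F=\im V=\Omega^{(p)}$, $\im F=\ker V$, and $\langle Fx,y\rangle=\langle x,Vy\rangle$. The restriction of $V$ to $\Omega$ is the linearization of the Cartier operator $\cC$.
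\item[(ii)] Over an algebraic closure $\bar L$, the triple $(H,F,V)$ is the reduction modulo $p$ of the contravariant Dieudonn\'e module $\D$ of the Jacobian.
\item[(iii)] $F$ and $V$ are horizontal, where $H^{(p)}$ carries the connection which kills the elements $1\otimes x$.
\item[(iv)] For $\omega,\omega'\in\Omega$ and $\xi\in\mathrm{Der}(L/\K)$, the product $\langle\nabla_\xi\omega,\omega'\rangle$ equals, up to a universal sign, the Serre pairing of $\kappa(\xi)$ with the quadratic differential $\omega\omega'$.
\end{itemize}
\end{lemma}

As $p\nmid|G|$, the first order deformations of a $G$-cover are classified by $H^1(X,T_X)^G$; see \cite{BM}. Hence this space is the image of $\kappa$. It is dual to the space of $G$-invariant regular quadratic differentials, so Lemma \ref{facts}(iv) has the following consequence.

\begin{lemma}\label{ks}
Let $\omega_k,\omega_k'\in\Omega$ be such that $\sum_k\omega_k\omega_k'$ is $G$-invariant. If $\sum_k\langle\nabla_\xi\omega_k,\omega'_k\rangle=0$ for all $\xi$, then $\sum_k\omega_k\omega'_k=0$.
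\end{lemma}

From the Chevalley--Weil formula (see \cite{Ka}) we need two facts. If $\rho$ is non-trivial of dimension $d$, and $I_1,\dots,I_r$ are inertia groups above the branch points, then
\begin{equation}\label{cw}
n(\rho)=d(2h-2)+\sum_{j=1}^r\bigl(d-\dim\rho^{I_j}\bigr),\qquad\text{and}\qquad c(\rho)=d(h-1)\ \text{ if } r=0.
\end{equation}

The following results are due to Mumford \cite{Mu}.

\begin{lemma}\label{mumford}
Let $p$ be odd.
\begin{itemize}
\item[(i)] Let a vector bundle of rank $2c$ carry a non-degenerate symmetric form. Given two isotropic subbundles of rank $c$, the dimension of the intersection of their fibres is locally constant modulo $2$.
\item[(ii)] In a family of vector bundles on a smooth projective curve, each with a non-degenerate symmetric form with values in the canonical bundle, $h^0$ is locally constant modulo $2$.
\end{itemize}
\end{lemma}

\section{Horizontal subspaces and abelian covers}\label{sec3}

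For an irreducible representation $\rho$, put
$$H_\rho=\Hom_G(\rho,H),\qquad \Omega_\rho=\Hom_G(\rho,\Omega),\qquad D_\rho=\Hom_G(\rho,\im F).$$
Then $H_\rho$ has dimension $n(\rho)$, and $\Omega_\rho$ has codimension $c(\rho)$ in it. Fix a basis $e_1,\dots,e_d$ of $\rho$ and the dual basis $e_1^*,\dots,e_d^*$ of $\rho^\vee$. The \emph{components} of $\omega\in H_\rho$ and $\omega'\in H_{\rho^\vee}$ are $\omega_k=\omega(e_k)$ and $\omega'_k=\omega'(e_k^*)$. The formula $\sum_k\langle\omega_k,\omega_k'\rangle$ defines a perfect pairing between $H_\rho$ and $H_{\rho^\vee}$, for which $\Omega_\rho^\perp=\Omega_{\rho^\vee}$.

For a subspace $M\subset H_\rho$, put
$$U(M)=M\cap\Omega_\rho,\qquad U'(M)=M^\perp\cap\Omega_{\rho^\vee}=(M+\Omega_\rho)^\perp.$$
Then
\begin{equation}\label{diff}
\dim U(M)-\dim U'(M)=\dim M-c(\rho).
\end{equation}
We call $M$ \emph{transversal} if $U(M)=0$ or $U'(M)=0$. We also define two subspaces of $H_{\rho^{(p)}}$ by
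$$\Phi(M)=F(M^{(p)}),\qquad \Psi(M)=V^{-1}(M^{(p)}).$$
By Lemma \ref{facts}(i), we have $\Phi(H_\rho)=\Psi(0)=D_{\rho^{(p)}}$ and
\begin{equation}\label{dims}
\dim\Phi(M)=\dim M-\dim U(M),\qquad\dim\Psi(M)=c(\rho)+\dim U(M).
\end{equation}
A subspace is \emph{canonical} if it is obtained from some $D_\rho$ by a finite, possibly empty, sequence of operations $\Phi$ and $\Psi$.

\begin{lemma}\label{product}
Let $M\subset H_\rho$ be canonical, and let $\omega\in U(M)$ and $\omega'\in U'(M)$. Then
\begin{itemize}
\item[(i)] $\sum_k\omega_k\omega'_k=0$;
\item[(ii)] the components of $\omega$ and $\omega'$ are killed by a power of $\cC$.
\end{itemize}
\end{lemma}

\begin{proof}
For any subspace $N$, the subspace $N^{(p)}$ is horizontal. By Lemma \ref{facts}(iii), so are $\Phi(N)$ and $\Psi(N)$. Hence $M$ is horizontal, and $\nabla_\xi\omega\in M$ for all $\xi$. Since $\omega'\in M^\perp$, we get $\sum_k\langle\nabla_\xi\omega_k,\omega_k'\rangle=0$. The quadratic differential $\sum_k\omega_k\omega'_k$ is $G$-invariant because $\sum_k e_k\otimes e_k^*$ is. Thus (i) follows from Lemma \ref{ks}.

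The operations $\Phi$ and $\Psi$ preserve inclusions, and $\Phi(N)\subset\Psi(N)$ for all $N$. By induction on the number of operations,
$$\Phi^e(H_\tau)\subset M\subset\Psi^e(0)$$
for some $e\ge1$, where $\tau^{(p^e)}=\rho$. As $F$ and $V$ are adjoint, $\Phi(N)^\perp=\Psi(N^\perp)$. Therefore $M^\perp\subset\Psi^e(0)$ as well. So $\omega$ and $\omega'$ are killed by the $e$-th iterate of $V$, which gives (ii).
\end{proof}

Each $\rho$ has a lift $\tilde\rho$ to $W(\K)$, unique up to isomorphism. Put $\D_\rho=\Hom_G(\tilde\rho,\D)$, so that $\D=\bigoplus_\rho\tilde\rho\otimes\D_\rho$. For an orbit $\oo=\{\rho_i\}$, the summands with $\rho\in\oo$ form a Dieudonn\'e submodule, the \emph{$\oo$-part} of $\D$. We write $\D_i$, $H_i$, $\Omega_i$, $D_i$ and $c_i$ for the objects attached to $\rho_i$. Frobenius induces semilinear injections $F\colon\D_i\to\D_{i+1}$, so the slopes of $F^\ell$ on $\D_i$ do not depend on $i$. Dividing them by $\ell$ and taking each $\ell d$ times gives the slopes of the $\oo$-part.

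\begin{proposition}\label{newton}
Suppose that all canonical subspaces of $H_\rho$ are transversal, for all $\rho\in\oo$. Then the slopes of the $\oo$-part of $\D$ are $\mu(\oo)$.
\end{proposition}

\begin{proof}
Extend scalars to $\bar L$ and regard $F$ and $V$ as semilinear maps. For $0\le s\le n$, let $P(s)$ be the sum of the $s$ smallest slopes of $F^\ell$ on $\D_i$. It is the smallest slope of $\bigwedge^sF^\ell$. By \eqref{mu}, we have to show that $P(s)$ equals
$$Q(s)=\sum_{i\in\mathbb{Z}/\ell}\max(0,s-c_i).$$
The map $F\colon\D_i\to\D_{i+1}$ has $c_i$ elementary divisors $1$ and $n-c_i$ elementary divisors $p$. Hence
$$\varphi_i=p^{-\max(0,s-c_i)}\textstyle\bigwedge^sF$$
maps $\bigwedge^s\D_i$ into $\bigwedge^s\D_{i+1}$. It follows that $P(s)\ge Q(s)$, with equality for $s=0$ and $s=n$. The function $P$ is convex, and $Q$ is linear away from the points $c_i$. So it suffices to prove equality when $s=c_j$ for some $j$, with $0<s<n$.

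Put $M_{j+1}=D_{j+1}$, and for all integers $i>j$ put
$$M_{i+1}=\begin{cases}\Phi(M_i)&\text{if } s\le c_i,\\ \Psi(M_i)&\text{if } s>c_i.\end{cases}$$
These subspaces are canonical, hence transversal. By \eqref{diff}, \eqref{dims} and induction, they all have dimension $s$. We claim that the reduction of $\varphi_i$ maps the line $\bigwedge^sM_i$ onto the line $\bigwedge^sM_{i+1}$.
\begin{itemize}
\item Suppose that $s\le c_i$. Then $M_i\cap\Omega_i=0$, so $F$ maps $M_i$ bijectively onto $M_{i+1}$.
\item Suppose that $s>c_i$, and write $c=c_i$. Then $M_i+\Omega_i=H_i$. Choose $y_{c+1},\dots,y_s\in\D_{i+1}$ such that the $Vy_k$ reduce to a basis of $M_i\cap\Omega_i$. Choose $x_1,\dots,x_c\in\D_i$ whose reductions complete it to a basis of $M_i$. Since $FV=p$,
\begin{multline*}
\varphi_i(x_1\wedge\dots\wedge x_c\wedge Vy_{c+1}\wedge\dots\wedge Vy_s)\\
=Fx_1\wedge\dots\wedge Fx_c\wedge y_{c+1}\wedge\dots\wedge y_s.
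\end{multline*}
The $Fx_k$ reduce to a basis of $D_{i+1}$, which is the kernel of $V$ on $H_{i+1}$. Together with the $y_k$, they therefore reduce to a basis of $\Psi(M_i)$.
\end{itemize}
This proves the claim. Thus the operator $p^{-Q(s)}\bigwedge^sF^\ell=\varphi_{j+\ell}\circ\dots\circ\varphi_{j+1}$ is not nilpotent modulo $p$. Its smallest slope is therefore $0$, that is, $P(s)=Q(s)$.
\end{proof}

The inequality $P\ge Q$ did not use transversality, and it holds for every member of $\cH$. This is the lower bound stated in the Introduction.

\subsection{Proof of Theorem \ref{th1} and Corollary \ref{cor}}

Let $\rho$ have dimension one, and let $M\subset H_\rho$ be canonical. If $M$ were not transversal, Lemma \ref{product}(i) would give two non-zero differentials on the integral curve $X$ with product zero. Hence, for any group $G$,
\begin{equation}\label{rankone}
\text{if $\dim\rho=1$, then every canonical subspace of $H_\rho$ is transversal.}
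\end{equation}
If $G$ is abelian, Proposition \ref{newton} now applies to every orbit. The $p$-rank is the multiplicity of the slope $0$, and the slope \eqref{mu} is $0$ exactly when $j\le\min_i c_i$. This proves Theorem \ref{th1}.

For fixed $m,a_1,\dots,a_r$, the curves \eqref{cyclic} form a family. The functions on $X$ of the form $y^bf(x)$ define a line bundle on $\mathbb{P}^1$ of degree $-\sum_i\{ba_i/m\}$. For $b\ne0$, its $H^1$ has dimension $c(b)$. Corollary \ref{cor} follows. \qed

\begin{remark}\label{dihedral}
Let $G=A\rtimes\langle\iota\rangle$, where $A$ is abelian and the involution $\iota$ acts on $A$ by inversion. Then the general member of every family is ordinary. Otherwise $\Omega\cap\im F$ contains an eigenvector $\omega\neq0$ of $A$. It also contains $\iota\omega$, and the product $\omega\cdot\iota\omega$ is $G$-invariant and non-zero. As $\im F$ is horizontal and isotropic, this contradicts Lemma \ref{ks}.
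\end{remark}

\section{Covers of curves of large genus}\label{sec4}

We begin with the parity used in the definition of $\nu(\oo)$.

\begin{lemma}\label{parity}
Let $\rho$ be symplectic. Then $a(\rho)$ is constant modulo $2$ on every family. If $r=0$, then $a(\rho)$ is even.
\end{lemma}

\begin{proof}
The spaces $H_\rho$, $\Omega_\rho$ and $D_\rho$ attached to the members of $\cH$ form vector bundles, since $F$ has constant rank. The alternating forms on $\rho$ and on $H$ give a non-degenerate symmetric form on $H_\rho$. Both $\Omega_\rho$ and $D_\rho$ are isotropic, of half the rank of $H_\rho$. By Lemma \ref{facts}(i), $a(\rho)=\dim(D_\rho\cap\Omega_\rho)$. So the first claim follows from Lemma \ref{mumford}(i).

Now let $\pi\colon X\to Y$ be an \'etale $G$-cover over $\K$. Let $B_Y$ be the sheaf of locally exact differentials of $Y$, which is a vector bundle on the Frobenius twist $Y^{(p)}$. It has a non-degenerate alternating form with values in the canonical bundle; see \cite[Section 4.1]{R1}. As $\pi$ is \'etale, $B_Y$ pulls back to $B_X$. Hence
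$$a(\rho)=h^0(B_Y\otimes E),\qquad E=\bigl(\rho^\vee\otimes\pi^{(p)}_*\cO_{X^{(p)}}\bigr)^G.$$
Here $E$ is a symplectic bundle of even rank $d$, so $B_Y\otimes E$ carries a symmetric form as in Lemma \ref{mumford}(ii). The group $\mathrm{Sp}_d$ is simply connected, so the stack of symplectic bundles of rank $d$ is connected \cite{DS}. Comparing $E$ with the trivial bundle, we obtain $a(\rho)\equiv d\cdot h^0(B_Y)\equiv0\pmod 2$.
\end{proof}

Let $X_0$ be a smooth connected $G$-cover of type $(h_0,r)$. Let $x_1,y_1,\dots,x_N,y_N$ be points of $X_0$ lying in $2N$ distinct free $G$-orbits. Identifying $gx_j$ with $gy_j$, for all $g\in G$ and all $j$, gives an irreducible nodal curve $X_0[\mathbf{x},\mathbf{y}]$. It is an admissible $G$-cover of a stable $r$-pointed curve of genus $h_0+N$.

\begin{lemma}\label{boundary}
Let $\cH$ be a family of type $(h,r)$ with $h=2|G|+N$ and $N\ge0$. Then there is a smooth connected $G$-cover $X_0$ over $\K$, of type $(2|G|,r)$, such that $X_0[\mathbf{x},\mathbf{y}]$ lies in $\overline{\cH}$ for every choice of the $2N$ points.
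\end{lemma}

\begin{proof}
We first work over $\mathbb{C}$, following \cite[Section 6]{DT}. Consider a connected branched $G$-cover of a closed oriented surface $\Sigma$ of genus at least $2|G|$. We claim that there is a non-separating simple closed curve on $\Sigma$, avoiding the branch points, which has trivial monodromy and over whose complement the cover is connected.

Take standard generators of the fundamental group of the punctured surface. Their images generate $G$, and a minimal generating subset of these images has at most $\log_2|G|$ elements. So $G$ is generated by the loops around the branch points together with the loops of at most $|G|$ handles. These handles and the branch points lie in a subsurface $\Sigma_1$ of genus at most $|G|$ with one boundary curve, and the cover is connected over $\Sigma_1$.

The complement of $\Sigma_1$ has genus at least $|G|$. Hence it contains a disc with $|G|$ holes whose inner boundary curves are independent in $H_1(\Sigma,\mathbb{Z})$. Let $\alpha_1,\dots,\alpha_{|G|}$ be the standard loops around the holes. Two of the products $\alpha_1\cdots\alpha_j$, for $0\le j\le|G|$, have the same image in $G$. So some $\alpha_{i+1}\cdots\alpha_j$ with $i<j$ has trivial image. This loop is freely homotopic to a simple closed curve outside $\Sigma_1$, which is non-separating since its homology class is non-zero. The claim follows.

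Cutting along this curve and attaching two discs gives a connected $G$-cover of a surface whose genus is smaller by one. We do this $N$ times, choosing each curve away from the earlier discs. Pinching the $N$ curves shows that every complex family of type $(h,r)$ has in its closure a curve $X_1[\mathbf{x},\mathbf{y}]$, with $X_1$ connected of type $(2|G|,r)$.

Now fix an embedding $W(\K)\subset\mathbb{C}$. By Theorem \ref{acv} and the remark after it, $\overline{\cH}$ is the special fibre of a connected component $\mathcal{Z}$ of $\overline{\mathcal{A}}_{h,r}\otimes W(\K)$. Take a complex point $X_1[\mathbf{x},\mathbf{y}]$ of $\mathcal{Z}$, and let $\mathcal{Z}_0$ be the component of $\overline{\mathcal{A}}_{2|G|,r}\otimes W(\K)$ containing $X_1$. The smooth members of $\mathcal{Z}_0$, together with $2N$ points in distinct free orbits, form an irreducible stack. Gluing maps this stack into a single connected component of $\overline{\mathcal{A}}_{h,r}\otimes W(\K)$, which must be $\mathcal{Z}$. So we may take for $X_0$ any smooth member of the special fibre of $\mathcal{Z}_0$.
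\end{proof}

Put $\Omega^0_\rho=\Hom_G(\rho,H^0(X_0,\Omega^1))$. For $\omega\in\Omega_\rho^0$ and $\omega'\in\Omega^0_{\rho^\vee}$, define
$$\sigma(\omega,\omega')=\sum_k(\omega_k\otimes\omega'_k+\omega_k'\otimes\omega_k)\in H^0(X_0\times X_0,\Omega^1\boxtimes\Omega^1).$$

\begin{lemma}\label{points}
Let $X_0$ have type $(2|G|,r)$, and let $N\ge\delta(4|G|+r)$. The points $x_j,y_j\in X_0(\K)$ can be chosen so that the following holds over every algebraically closed extension of $\K$. If $\dim\rho>1$, and $\omega\in\Omega^0_\rho$ and $\omega'\in\Omega^0_{\rho^\vee}$ are non-zero, and $\sigma(\omega,\omega')$ vanishes at all the pairs $(x_j,y_j)$, then $\rho$ is symplectic and $\omega(\rho)=\omega'(\rho^\vee)$.
\end{lemma}

\begin{proof}
For $\dim\rho>1$, let $T_\rho$ be the open subset of $\mathbb{P}(\Omega_\rho^0)\times\mathbb{P}(\Omega^0_{\rho^\vee})$ where $\sigma(\omega,\omega')\neq0$. Let $T$ be the disjoint union of the $T_\rho$. By \eqref{cw}, $\dim T<N$.

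Pick one point in each irreducible component of $T$. As $X_0\times X_0$ is irreducible, a general pair $(x_1,y_1)$ is not a zero of any of the corresponding sections. So the locus in $T$ where $\sigma$ vanishes at $(x_1,y_1)$ has smaller dimension than $T$. Repeating the argument with this locus, we reach the empty set after at most $N$ steps. Each pair is general, so the points can be taken in distinct free orbits. With this choice, the hypotheses of the lemma imply $\sigma(\omega,\omega')=0$, that is,
\begin{equation}\label{skew}
\sum_k\omega_k\otimes\omega_k'=-\sum_k\omega'_k\otimes\omega_k.
\end{equation}

Since $\rho$ is irreducible, the $\omega_k$ are linearly independent, and so are the $\omega'_k$. By \eqref{skew} they span the same space. Hence $\omega'=\omega\circ\beta$ for a $G$-isomorphism $\beta\colon\rho^\vee\to\rho$. A group of odd order has no non-trivial self-dual irreducible representation, so $|G|$ is even and $p$ is odd. By \eqref{skew} again, the non-degenerate invariant tensor $\sum_ke_k\otimes\beta(e_k^*)$ is skew-symmetric. Thus $\rho$ is symplectic.
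\end{proof}

The next lemma shows what remains of the relation in Lemma \ref{product} at a node.

\begin{lemma}\label{node}
Let $R$ be a complete discrete valuation ring of characteristic $p$ with algebraically closed residue field. Let $\mathcal{X}$ be a nodal curve over $R$ with smooth generic fibre. Let $\eta_k,\eta_k'$ be sections of the relative dualizing sheaf which are killed by a power of $\cC$ on the geometric generic fibre. Then the following hold.
\begin{itemize}
\item[(i)] The reductions $\bar\eta_k,\bar\eta'_k$ are regular on the normalization of the special fibre.
\item[(ii)] Suppose that $\sum_k\eta_k\eta_k'=0$, and let $x,y$ be the two points above a node. Then $\sum_k(\bar\eta_k\otimes\bar\eta'_k+\bar\eta_k'\otimes\bar\eta_k)$ vanishes at $(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
\'Etale locally at the node, $\mathcal{X}$ has an equation $uv=\varepsilon$, where $\varepsilon\ne0$ lies in the maximal ideal of $R$. We may assume that $u$ is a local parameter at $x$ and $v$ at $y$. A section of the dualizing sheaf is $\eta=f\,du/u$, and $f$ has a unique expansion
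$$f=\alpha+\sum_{j\ge1}\beta_ju^j+\sum_{j\ge1}\gamma_jv^j,\qquad\alpha,\beta_j,\gamma_j\in R.$$
Write $\alpha=\alpha(\eta)$, and extend this linear form to the regular differentials on the geometric generic fibre.

Let $\theta$ be the $R$-derivation with $\theta u=u$ and $\theta v=-v$. On the geometric generic fibre we can write $f=\sum_{j=0}^{p-1}f_j^pu^j$ locally, and then
$$\cC\eta=f_0\,\frac{du}{u},\qquad f_0^p=f-\theta^{p-1}f.$$
The expansion of $\theta^{p-1}f$ has no constant term. The constant term of $f_0^p$ is the $p$-th power of that of $f_0$. Therefore $\alpha(\eta)=\alpha(\cC\eta)^p$, and $\alpha(\eta)=0$ whenever a power of $\cC$ kills $\eta$. In that case
$$\bar\eta=(\bar\beta_1+\bar\beta_2u+\cdots)\,du\ \text{ at }x,\qquad\bar\eta=-(\bar\gamma_1+\bar\gamma_2v+\cdots)\,dv\ \text{ at }y.$$
This proves (i).

Let $\beta_{kj},\gamma_{kj}$ and $\beta'_{kj},\gamma'_{kj}$ be the coefficients of $\eta_k$ and $\eta_k'$. Since $\alpha(\eta_k)=\alpha(\eta'_k)=0$, the constant term of the relation $\sum_k\eta_k\eta'_k=0$ is
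$$\sum_{j\ge1}\varepsilon^j\sum_k(\beta_{kj}\gamma'_{kj}+\beta_{kj}'\gamma_{kj})=0.$$
Dividing by $\varepsilon$ and reducing gives $\sum_k(\bar\beta_{k1}\bar\gamma'_{k1}+\bar\beta'_{k1}\bar\gamma_{k1})=0$, which is (ii).
\end{proof}

\begin{proposition}\label{transversal}
Assume \eqref{large}, and let $M\subset H_\rho$ be a canonical subspace which is not transversal. Then $\rho$ is symplectic, $\dim M=c(\rho)$, and $\dim U(M)=1$.
\end{proposition}

\begin{proof}
By \eqref{rankone}, $\dim\rho>1$. Take $X_0$ as in Lemma \ref{boundary} and points $x_j,y_j$ as in Lemma \ref{points}. Canonical subspaces are compatible with extensions of $L$, so the statement does not depend on the choice of $S$. We may therefore assume that some $z\in S(\K)$ corresponds to $X_0[\mathbf{x},\mathbf{y}]$.

Blowing up $z$ gives a discrete valuation ring with fraction field $L$ which dominates $\cO_{S,z}$. Extend it to a complete discrete valuation ring $R$ with algebraically closed residue field. We obtain a nodal curve $\mathcal{X}$ over $R$ with an action of $G$. Up to extension of scalars, its generic fibre is $X$ and its special fibre is $X_0[\mathbf{x},\mathbf{y}]$.

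The sections of the relative dualizing sheaf form a free $R$-module $\Lambda$, whose formation commutes with base change. Since $p\nmid|G|$, the same is true of $\Lambda_\rho=\Hom_G(\rho,\Lambda)$. The intersection of $\Lambda_\rho$ with $U(M)\otimes_L\mathrm{Frac}(R)$ is a direct summand of $\Lambda_\rho$. So its reduction $U_0$ has the same dimension as $U(M)$. In the same way, $U'(M)$ gives a space $U_0'$ of the same dimension as $U'(M)$. Both are non-zero, as $M$ is not transversal.

The two conclusions of Lemma \ref{product} are preserved by extension of scalars. By Lemma \ref{node}(i), $U_0$ and $U'_0$ are subspaces of $\Omega_\rho^0$ and $\Omega^0_{\rho^\vee}$ over the residue field of $R$. By Lemma \ref{node}(ii), $\sigma(\omega,\omega')$ vanishes at all the pairs $(x_j,y_j)$, for all $\omega\in U_0$ and $\omega'\in U'_0$. By Lemma \ref{points}, $\rho$ is symplectic, and all non-zero elements of $U_0$ and $U_0'$ have the same image. Schur's lemma gives $\dim U_0=\dim U_0'=1$. Finally, $\dim M=c(\rho)$ by \eqref{diff}.
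\end{proof}

\subsection{Proof of Theorem \ref{th2}}

If $\oo$ is not symplectic, Propositions \ref{transversal} and \ref{newton} show that the $\oo$-part of $\D$ has slopes $\mu(\oo)$.

Let $\oo$ be symplectic. Then $n=2c$ and $c_i=c$ for all $i$, and $c\ge1$ by \eqref{cw}. Put $\epsilon_i=\dim(D_i\cap\Omega_i)$. By Proposition \ref{transversal}, $\epsilon_i\in\{0,1\}$. By Lemma \ref{parity}, $\epsilon_i\equiv a(\rho_i)\pmod2$ for every member of $\cH$. If all the $\epsilon_i$ vanish, then $\Phi(D_i)=\Psi(D_i)=D_{i+1}$ by \eqref{dims}. So Proposition \ref{newton} applies and gives the slopes $\mu(\oo)=\nu(\oo)$.

Suppose that some $\epsilon_i$ is $1$, and consider the canonical subspaces $\Phi^e(H_0)\subset D_e$ for $e\ge1$. By \eqref{dims}, they equal $D_e$ up to the first $e$ with $\epsilon_e=1$, and the next one has dimension $c-1$. Canonical subspaces of dimension $c-1$ are transversal by Proposition \ref{transversal}, so all later ones also have dimension $c-1$. Hence the part of slope $0$ of each $\D_i$ has rank $c-1$.

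The polarization and the alternating form on $\tilde\rho_i$ give a perfect symmetric form on $\D_i$. Up to a unit and the Frobenius of $W(\bar L)$, the map $F$ multiplies these forms by $p$. So the part of slope $1$ also has rank $c-1$. The local-local part $N_i$ of $\D_i$ then has rank $2$, and the form on it is perfect. As $p$ is odd and $\bar L$ is algebraically closed, $N_i$ is the direct sum of its two isotropic lines. The map $F$ sends one of them, $A_i$, onto an isotropic line of $N_{i+1}$. It sends the other one, $B_i$, onto $p$ times the remaining isotropic line.

Modulo $p$, the local-local part of $\Omega_i=\ker F$ is $B_i$, and that of $D_i=\im F$ is $F(A_{i-1})$. Moreover $D_i\cap\Omega_i$ lies in the local-local part, as it is killed by $F$ and $V$. Hence
$$F(A_{i-1})=\begin{cases}A_i&\text{if }\epsilon_i=0,\\ B_i&\text{if }\epsilon_i=1.\end{cases}$$
It follows that $F^j(A_0)$ lies in $B_j$ if $\epsilon_1+\dots+\epsilon_j$ is odd, and in $A_j$ otherwise. Each passage through some $B_j$ contributes one factor $p$. Thus
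$$F^{2\ell}(A_0)=p^{2\ell\lambda}A_0,\qquad F^{2\ell}(B_0)=p^{2\ell(1-\lambda)}B_0.$$
So the two remaining slopes are $\lambda$ and $1-\lambda$, and the $\oo$-part has slopes $\nu(\oo)$. \qed

\subsection{Proof of Theorem \ref{th3}}

Let $\cH$ be a family of $G$-covers of type $(h,0)$. Condition \eqref{large} holds. By \eqref{cw}, $c(\rho)$ is constant on each orbit, so all the slopes \eqref{mu} are $0$ or $1$. By Lemma \ref{parity}, $\nu(\oo)=\mu(\oo)$ for every symplectic orbit. By Theorem \ref{th2}, the general member of $\cH$ is ordinary.

There are finitely many such families, each of dimension $3h-3$. So the curves of genus $h$ which have a non-ordinary connected \'etale $G$-cover lie in a proper closed subset of the moduli space. Let $Y$ lie outside it. Let $Z\to Y$ be as in the statement, with normal $p$-subgroup $P$. Then $Z/P$ is ordinary. Write $g$ for the genus and $\gamma$ for the $p$-rank. The Deuring--Shafarevich formula \cite[Theorem 11.62]{HKT} and the Hurwitz formula, applied to the \'etale cover $Z\to Z/P$, give
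$$\gamma(Z)-1=|P|\,(\gamma(Z/P)-1)=|P|\,(g(Z/P)-1)=g(Z)-1.$$
Hence $Z$ is ordinary. \qed

\begin{remark}\label{quaternion}
The lists $\nu(\oo)$ in Theorem \ref{th2} cannot be replaced by $\mu(\oo)$. Let $p\equiv5,7\pmod8$, and let $C$ be the genus two curve $y^2=x^5-x$. The maps
$$(x,y)\mapsto(-x,\sqrt{-1}\,y),\qquad(x,y)\mapsto(1/x,\sqrt{-1}\,y/x^3)$$
generate a quaternion group $G$ of order $8$. The cover $C\to C/G$ has type $(0,3)$, and $H^0(C,\Omega^1)$ is the symplectic representation $\rho$ of dimension $2$.

All exponents in $(x^5-x)^{(p-1)/2}$ are congruent to $(p-1)/2$ modulo $4$, while none of $p-1$, $p-2$, $2p-1$, $2p-2$ is. So the Cartier operator of $C$ vanishes, and $a(\rho)=1$. For $h\ge1$, attach a copy of a fixed pointed curve of genus $h$ to each point of a free orbit of $C$. This gives an admissible cover of compact type. It still has odd $a(\rho)$, because $\rho$ occurs twice in the regular representation. The first part of the proof of Lemma \ref{parity} only uses the Jacobian, so it applies to covers of compact type. Hence for every $h$ there is a family of type $(h,3)$ without ordinary members, although its polygon $\mu(\cH)$ is ordinary.
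\end{remark}

\end{document}
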